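\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{C}P}
\def\tHam{\widetilde{Ham}}
\def\supp{\operatorname{supp}}

\title[Calabi quasimorphisms and K\"ahler--Einstein metrics]{Calabi quasimorphisms on Hamiltonian groups and K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Quantum homology provides Calabi quasimorphisms on the universal cover of the Hamiltonian diffeomorphism group of every toric manifold and every point blowup. We show that the group itself often has none. If a closed symplectic four-manifold is monotone, or is rational with $b_2\leq 2$, then its Hamiltonian group carries a stable Calabi quasimorphism if and only if the symplectic form is K\"ahler--Einstein. In the other cases it carries no Calabi quasimorphism of any kind, except on blowups of $\CP^2$ of size less than $1/3$. We also prove nonexistence for suitable forms on all blown-up ruled surfaces, and for toric manifolds in every dimension at least four. These results need no continuity hypothesis, because every Calabi quasimorphism turns out to be continuous along circle actions.
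\end{abstract}
\maketitle

\section{Introduction}

The Hamiltonian diffeomorphism group $Ham(M,\omega)$ of a closed symplectic manifold is simple \cite{Ban}, so the Calabi homomorphisms of small open subsets of $M$ do not extend to a homomorphism on it. Entov and Polterovich \cite{EP03} discovered that they can extend to a \emph{quasimorphism}, as happens for $\CP^n$ and for the monotone $S^2\times S^2$. Their construction naturally takes place on the universal cover $\tHam(M,\omega)$, and there it has been carried very far. It applies whenever some deformation of quantum homology has a field summand \cite{U},\cite{FOOO}, and hence to all toric manifolds and all point blowups \cite[Theorem 1.6]{U}. Whether these quasimorphisms can be arranged to descend to $Ham(M,\omega)$ is left open in a footnote to the introduction of \cite{U}.

Particular quasimorphisms are known not to descend. Ostrover \cite{Os} showed this for the spectral quasimorphisms of nonmonotone $S^2$-bundles over $S^2$. On monotone manifolds the obstruction for spectral quasimorphisms is Polterovich's action--Maslov homomorphism \cite{Po},\cite{EP09}, which Shelukhin \cite{Sh} related to the Futaki invariant; see also \cite{M10}. Such results do not decide whether $Ham(M,\omega)$ has a Calabi quasimorphism. A manifold can have uncountably many of them on the universal cover \cite{FOOO}, an affine combination of two may descend although neither does, and the definition does not require any relation to Floer theory, or even continuity.

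In this paper we find obstructions that apply to \emph{all} Calabi quasimorphisms, and we show that they are sharp for the most familiar four-manifolds. Definitions are recalled in Section \ref{conv}.

\subsection{Four-manifolds}
For $0<\lambda<1$ let $X_\lambda$ be the one-point blowup of $\CP^2$ in which a line has area $1$ and the exceptional sphere has area $\lambda$. It is monotone when $\lambda=1/3$.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed symplectic four-manifold which is either monotone or diffeomorphic to one of $\CP^2$, $S^2\times S^2$, $\CP^2\#\overline{\CP^2}$.
\begin{itemize}
\item[(i)] $Ham(M,\omega)$ has a stable Calabi quasimorphism if and only if $\omega$ is the K\"ahler form of a K\"ahler--Einstein metric.
\item[(ii)] If $\omega$ is not K\"ahler--Einstein, then $Ham(M,\omega)$ has no Calabi quasimorphism at all, unless $(M,\omega)$ is a rescaling of $X_\lambda$ with $\lambda<1/3$. In that case it has one which is Lipschitz for Hofer's metric.
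\end{itemize}
\end{theorem}

Thus a monotone blowup of $\CP^2$ at $k$ points has a Calabi quasimorphism on its Hamiltonian group exactly when $k\neq 1,2$. On the universal cover, all of the manifolds in Theorem \ref{main} have stable Calabi quasimorphisms.

One of our obstructions is local. Write $D(a)$ and $S^2(a)$ for the open disc and the sphere of area $a$.

\begin{theorem}\label{local}
If a closed symplectic four-manifold $(M,\omega)$ contains an open subset symplectomorphic to $D(a)\times S^2(b)$ with $a>b$, then $Ham(M,\omega)$ has no Calabi quasimorphism.
\end{theorem}

This applies to $\Sigma\times S^2$ whenever the closed surface $\Sigma$, of any genus, has larger area than $S^2$. It applies to any ruled surface with sufficiently large base, and to sufficiently small blowups of these. The criterion of \cite{U} for the universal cover is invariant under deformations of $\omega$. By Theorems \ref{main} and \ref{local}, no such criterion can characterize existence on the group itself. The inequality $a>b$ is sharp, since $S^2(b)\times S^2(b)$ contains $D(b)\times S^2(b)$.

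\subsection{Toric manifolds}
Let $M^{2n}$ be a closed toric manifold with moment map $\Phi\co M\to\Delta\subset\R^n$. Let $b_\Delta$ be the barycenter of $\Delta$, and let $\mathcal{N}\subset\Delta$ be the compact set of points whose fibers are not displaceable.

\begin{theorem}\label{toric}
Let $n\geq 2$.
\begin{itemize}
\item[(i)] If some affine function with integral linear part vanishes on $\mathcal{N}$ but not at $b_\Delta$, then $Ham(M,\omega)$ has no Calabi quasimorphism.
\item[(ii)] If $b_\Delta$ is not in the convex hull of $\mathcal{N}$, then $Ham(M,\omega)$ has no stable Calabi quasimorphism.
\end{itemize}
\end{theorem}

\begin{cor}\label{toriccor}
\begin{itemize}
\item[(i)] The Hamiltonian group of $S^2(a_1)\times\cdots\times S^2(a_n)$ has a Calabi quasimorphism if and only if $a_1=\cdots=a_n$.
\item[(ii)] Let $M$ be a monotone toric manifold which has real dimension at most six, or whose polytope satisfies the star Ewald condition of \cite{M11}. If the toric variety $M$ has no K\"ahler--Einstein metric, then $Ham(M,\omega)$ has no Calabi quasimorphism.
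\end{itemize}
\end{cor}

\subsection{Automatic continuity}
For quasimorphisms that are assumed continuous in Hofer's metric, Theorem \ref{toric} is a short step from the partition of unity argument by which Entov and Polterovich \cite{EP06} treat stems. Without this assumption, the value of a quasimorphism on a circle action might depend on the \emph{derivative} of the Hamiltonian along a nondisplaceable fiber. The following result excludes this. Here $\zeta_\mu$ is the functional defined in (\ref{zeta}).

\begin{theorem}\label{cont}
Let $(M,\omega)$ be closed of dimension at least four. Let $K\co W\to\R$ generate a circle action on an open subset $W\subset M$, and let $\chi\in C_c^\infty(W)$ be invariant. There is a constant $C$ such that, for every Calabi quasimorphism $\mu$ on $\tHam(M,\omega)$ with defect $D$ and every smooth $f\co\R\to\R$,
\[ |\zeta_\mu(\chi\cdot f(K))|\leq CD\sup|f|. \]
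\end{theorem}

\subsection{Summary of the paper, and its limits}
Section \ref{contsec} proves Theorem \ref{cont} by a variant of Banyaga's fragmentation argument \cite{Ban}, in which the number of pieces does not depend on the derivatives of $f$. Section \ref{toricsec} combines this with McDuff's probes \cite{M11}. Section \ref{localsec} proves Theorem \ref{local} by comparing two circle actions that agree outside a compact set. Pairs of this kind were used by Kislev \cite{Ki} to construct compactly supported loops with nonzero Calabi invariant. Section \ref{dpsec} proves the existence results, mainly by showing that the action--Maslov homomorphism vanishes on monotone blowups of $\CP^2$ at three or more points. Section \ref{end} assembles the proof of Theorem \ref{main}.

The classification is complete only in the cases listed in Theorem \ref{main} and Corollary \ref{toriccor}(i). We do not classify arbitrary symplectic forms on rational surfaces. We also do not settle the harder problem of existence on the universal cover when quantum homology has no field summand, as for the standard torus $T^4$. Our obstructions come from Hamiltonian loops and say nothing about that problem.

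\subsection{Some conventions}\label{conv}
\begin{itemize}
\item[(a)] $(M,\omega)$ is closed and connected of dimension $2n$. We put $V=\int_M\omega^n$ and $\langle F\rangle=V^{-1}\int_MF\omega^n$. \emph{Monotone} means that $[\omega]$ is a positive multiple of $c_1$.
\item[(b)] A Hamiltonian $H\co[0,1]\times M\to\R$ has vector field given by $\iota_{X_H}\omega=-dH$. Its flow $\phi_H^t$ determines $\tilde\phi_H\in\tHam(M,\omega)$. Circle actions have period $1$.
\item[(c)] A map $\mu$ from a group to $\R$ is a \emph{quasimorphism} with defect $D$ if $|\mu(gh)-\mu(g)-\mu(h)|\leq D$ for all $g,h$. It is \emph{homogeneous} if $\mu(g^k)=k\mu(g)$ for $k\in\Z$. Homogeneous quasimorphisms are additive on commuting elements.
\item[(d)] An open set is \emph{admissible} if it is displaceable and $\omega$ is exact on it. A \emph{Calabi quasimorphism} on $\tHam(M,\omega)$ is a homogeneous quasimorphism with $\mu(\tilde\phi_H)=\int_0^1\int_MH_t\,\omega^n dt$ whenever $H$ is compactly supported in an admissible set. Calabi quasimorphisms on $Ham(M,\omega)$ are identified with those that vanish on the central subgroup $\pi_1Ham(M,\omega)$. In \cite{U} the Calabi property is required on all displaceable sets. Our nonexistence results use only the weaker condition, while the quasimorphisms in our existence results satisfy the stronger one.
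\item[(e)] $\mu$ is \emph{stable} \cite{EPZ} if, for all $H,G$ of mean zero at each time,
\[ \int_0^1\min(H_t-G_t)\,dt\leq \frac{\mu(\tilde\phi_G)-\mu(\tilde\phi_H)}{V}\leq\int_0^1\max(H_t-G_t)\,dt. \]
\item[(f)] The existence of (stable) Calabi quasimorphisms is unaffected by rescaling $\omega$, which we do freely.
\end{itemize}

\section{Continuity along circle actions}\label{contsec}

Fix a Calabi quasimorphism $\mu$ on $\tHam(M,\omega)$ with defect $D$. For $F\in C^\infty(M)$ set
\begin{equation}\label{zeta}
\zeta(F)=\zeta_\mu(F)=\langle F\rangle-V^{-1}\mu(\tilde\phi_F).
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $\{F,G\}=0$ then $\zeta(F+G)=\zeta(F)+\zeta(G)$. In particular $\zeta(rF)=r\zeta(F)$ for $r\in\mathbb{Q}$.
\item[(ii)] If $F$ is supported in an admissible set then $\zeta(F)=0$.
\item[(iii)] If $\mu$ is stable and $F\geq 0$ then $\zeta(F)\geq 0$.
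\item[(iv)] If $\mu$ descends to $Ham(M,\omega)$ and $\phi_F^1=\phi_G^1$, then $\zeta(F)-\zeta(G)=\langle F\rangle-\langle G\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), $\tilde\phi_F$ and $\tilde\phi_G$ commute and have product $\tilde\phi_{F+G}$. Part (ii) is the Calabi property. Part (iii) is stability for the pair $F-\langle F\rangle$ and $0$. In (iv) we have $\mu(\tilde\phi_F)=\mu(\tilde\phi_G)$.
\end{proof}

We also need the following well-known fact.

\begin{lemma}\label{small}
A closed submanifold $Z\subset M$ of dimension less than $n$ is displaceable.
\end{lemma}
\begin{proof}
The vector $X_H(x)$ is tangent to $Z$ exactly when $dH_x$ annihilates $(T_xZ)^\omega$. The restriction of $dH$ to $(TZ)^\omega$ is a section of a bundle of rank $2n-\dim Z>\dim Z$. Choose a finite-dimensional space of functions whose differentials span every cotangent space. By Sard's theorem, this section has no zeros for almost every $H$ in that space. For such an $H$, compactness gives $\phi_H^t(Z)\cap Z=\varnothing$ for all small $t>0$.
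\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Every orbit in $W$ is a point or a circle, and $n\geq 2$. By Lemma \ref{small} a sufficiently small invariant tubular neighborhood of it is displaceable. This neighborhood has vanishing second cohomology, so it is admissible. Cover $\supp\chi$ by finitely many such sets $U_1,\ldots,U_m\subset W$. Using an invariant partition of unity, write $\chi=\chi_1+\cdots+\chi_m$ with each $\chi_j\in C_c^\infty(U_j)$ invariant. Choose invariant functions $h_j\in C_c^\infty(U_j)$ equal to $1$ on $\supp\chi_j$. Finally choose $B>0$ with
\[ \left|\{\chi_1+\cdots+\chi_{j-1},h_j\}\right|\leq B\qquad(1\leq j\leq m). \]
None of these choices involves $\mu$ or $f$.

Suppose first that $\sup|f|\leq 1/(2B)$. Put $F_0=0$ and $F_j=(\chi_1+\cdots+\chi_j)f(K)$, so that $F:=F_m=\chi f(K)$. Since $h_j$ is invariant we have $\{f(K),h_j\}=0$, and therefore
\[ |\{F_{j-1},h_j\}|=|f(K)|\cdot|\{\chi_1+\cdots+\chi_{j-1},h_j\}|\leq\frac12 . \]
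The derivative of $f$ does not appear here. It follows that $|h_j\circ\phi_{F_{j-1}}^t-h_j|\leq 1/2$ for $0\leq t\leq 1$.

Let $g_j=\tilde\phi_{F_{j-1}}^{-1}\tilde\phi_{F_j}$. This element is generated by the Hamiltonian
\[ (F_j-F_{j-1})\circ\phi_{F_{j-1}}^t=(\chi_jf(K))\circ\phi_{F_{j-1}}^t. \]
If this function is nonzero at $x$, then $h_j(\phi_{F_{j-1}}^t(x))=1$, and so $h_j(x)\geq 1/2$. Hence it is supported in the compact subset $\{h_j\geq 1/2\}$ of $U_j$, and the Calabi property gives
\[ \mu(g_j)=\int_M\chi_jf(K)\,\omega^n. \]
Since $\tilde\phi_F=g_1\cdots g_m$, we obtain $|\mu(\tilde\phi_F)-\int_MF\omega^n|\leq(m-1)D$. That is, $|\zeta(F)|\leq (m-1)D/V$.

For a general bounded $f\neq 0$, choose a rational $r>0$ with $1/(4B)\leq r\sup|f|\leq 1/(2B)$. Applying the above to $rf$ and using Lemma \ref{basic}(i) proves the theorem with $C=4B(m-1)/V$.
\end{proof}

\begin{cor}\label{germ}
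In the setting of Theorem \ref{cont}, suppose that $\zeta(\chi f(K))=0$ for every smooth $f$ which vanishes near $0$. Then $\zeta(\chi K)=0$.
\end{cor}
\begin{proof}
Given $\delta>0$, write $s=f(s)+g(s)$, where $f$ vanishes near $0$ and $\sup|g|\leq\delta$. The functions $\chi f(K)$ and $\chi g(K)$ Poisson commute. Hence $|\zeta(\chi K)|=|\zeta(\chi g(K))|\leq CD\delta$.
\end{proof}

\section{Toric manifolds}\label{toricsec}

\begin{proof}[Proof of Theorem \ref{toric}]
Suppose that $\mu$ is a Calabi quasimorphism on $Ham(M,\omega)$. We make two observations.

First, if a smooth function $g$ on $\Delta$ vanishes near $\mathcal{N}$, then
\begin{equation}\label{null}
\zeta(g\circ\Phi)=0.
\end{equation}
Indeed, each fiber over $\supp g$ is a displaceable isotropic torus, and so has an admissible neighborhood of the form $\Phi^{-1}(U)$. A partition of unity on $\Delta$ writes $g\circ\Phi$ as a finite sum of commuting functions supported in such sets. Now apply Lemma \ref{basic}(i),(ii).

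Second, if $\ell$ is affine with integral linear part, then $K=\ell\circ\Phi$ generates a circle action. The measure $\Phi_*\omega^n$ is a multiple of Lebesgue measure on $\Delta$, so Lemma \ref{basic}(iv) gives
\begin{equation}\label{bar}
\zeta(K)=\langle K\rangle=\ell(b_\Delta).
\end{equation}

For (i), take $\ell$ as in the statement. If $f$ vanishes near $0$ then $f\circ\ell$ vanishes near $\mathcal{N}$, so $\zeta(f(K))=0$ by (\ref{null}). Corollary \ref{germ}, with $W=M$ and $\chi=1$, gives $\zeta(K)=0$. This contradicts (\ref{bar}).

For (ii), choose $\ell$ with integral linear part such that $\ell>0$ on $\mathcal{N}$ and $\ell(b_\Delta)<0$. Write $\ell=g_1+g_2$ with $g_1\geq 0$ and with $g_2$ vanishing near $\mathcal{N}$. If $\mu$ is stable then $\zeta(K)=\zeta(g_1\circ\Phi)\geq 0$, again contradicting (\ref{bar}).
\end{proof}

\subsection{Examples}
Fibers over $\partial\Delta$ are displaceable by Lemma \ref{small}. For interior fibers we use \cite[Lemma 2.4]{M11}. A \emph{probe} is a segment which enters $\Delta$ at an interior point of a facet and continues to $\partial\Delta$, in an integral direction whose pairing with the primitive normal of that facet is $\pm1$. The lemma says that the fiber over any point less than halfway along a probe is displaceable. The nondisplaceable sets below are essentially computed in \cite{M11}. We include the verifications since we need the precise locations.

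\begin{prop}\label{spheres}
If $a_1,\ldots,a_n$ are not all equal, then the Hamiltonian group of $S^2(a_1)\times\cdots\times S^2(a_n)$ has no Calabi quasimorphism.
\end{prop}
\begin{proof}
We may assume that $a_1=a>1$ and $a_2=1$. The manifold $S^2(a)\times S^2(1)$ is symplectomorphic to the toric manifold of the trapezoid
\[ \{x\geq 0,\ \ 0\leq y\leq 1,\ \ x+2y\leq a+1\} \]
(see \cite{LM},\cite{AM}). Horizontal probes from the left and right facets displace all interior points off the line $x+y=(a+1)/2$. This line joins interior points of the bottom and top facets. Probes along it displace all of its points except the one with $y=1/2$. On the other hand, the barycenter has
\[ y=\frac1a\int_0^1t(a+1-2t)\,dt=\frac12-\frac1{6a}. \]
Give the remaining spheres their usual toric structures. On the product, $\ell=y-1/2$ vanishes on $\mathcal{N}$ but not at the barycenter, and Theorem \ref{toric}(i) applies.
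\end{proof}

\begin{prop}\label{hirz}
The group $Ham(X_\lambda)$ has no stable Calabi quasimorphism. If $\lambda\geq 1/3$ it has no Calabi quasimorphism.
\end{prop}
\begin{proof}
The polytope is $\{x\geq0,\ y\geq 0,\ \lambda\leq x+y\leq 1\}$. Its barycenter is $(\bar t,\bar t)$, where
\begin{equation}\label{tbar}
\bar t=\frac{1+\lambda+\lambda^2}{3(1+\lambda)}=\frac13+\frac{\lambda^2}{3(1+\lambda)}=\frac{1+\lambda}4+\frac{(1-\lambda)^2}{12(1+\lambda)}.
\end{equation}
Probes in the directions $\pm(1,-1)$ displace the interior points off the diagonal. For a point $(t,t)$ with $\lambda/2<t<1/2$, consider the horizontal chord of the polytope through it.
\begin{itemize}
\item If $t>\lambda$, the chord is $0\leq x\leq 1-t$ and is a probe from either end. The point is displaced unless $t=1/3$.
\item If $t<\lambda$, the chord is $\lambda-t\leq x\leq 1-t$ and is a probe from either end. The point is displaced unless $t=(1+\lambda)/4$. This exception occurs only if $\lambda>1/3$.
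\item If $t=\lambda$, the chord is a probe from its right end. It displaces the point if $\lambda>1/3$.
\end{itemize}
So for $\lambda\geq 1/3$ the only possible point of $\mathcal{N}$ has $t=(1+\lambda)/4$. For $\lambda<1/3$ the only possible points have $t=\lambda$ or $t=1/3$. In view of (\ref{tbar}), Theorem \ref{toric}(i) applies in the first case and Theorem \ref{toric}(ii) in the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toriccor}(ii)]
Place the center of the monotone polytope at the origin. McDuff \cite[Theorems 1.1 and 1.2]{M11} shows that $\mathcal{N}\subset\{0\}$ under either hypothesis. Wang and Zhu \cite{WZ} show that a toric Fano manifold with $b_\Delta=0$ has a K\"ahler--Einstein metric. Thus $b_\Delta\neq 0$, and Theorem \ref{toric}(i) applies with $\ell$ one of the coordinate functions.
\end{proof}

\section{A local obstruction}\label{localsec}

We now prove Theorem \ref{local}. Rescale so that $b=1<a$, and let $W=D(a)\times S^2(1)\subset M$. Let $K_0\co S^2(1)\to[-\frac12,\frac12]$ be the height function, regarded also as a function on $W$. It generates a circle action on $W$, and we begin by constructing a second one.

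\subsection{A twisted circle action}
Let $\sigma$ be an area form on $S^2$ of total area $a-1$. Choose disjoint closed discs $B_1',B_2'\subset S^2$, each of area less than $(a-1)/2$, and smaller closed discs $B_i$ in their interiors. Let $\beta\geq 0$ be a two-form supported in $B_1\cup B_2$, with integral $1$ over each $B_i$. Let $Q\to S^2$ be a principal $\R/\Z$-bundle with a connection form $\alpha$ of curvature $\beta$. The form
\[ \Omega=\sigma+d\left((s+\tfrac12)\alpha\right) \]
is symplectic on $Q\times[-\frac12,\frac12]$. Collapsing the circle orbits in the boundary gives a closed symplectic manifold $(Y,\Omega)$. It has a projection $\pi\co Y\to S^2$ with spherical fibers of area $1$, and a circle action generated by $K=s$. The reduced space at level $s$ is $S^2$ with the form
\[ \sigma_s=\sigma+(s+\tfrac12)\beta, \]
which has total area $a+2s$. Consequently
\begin{equation}\label{third}
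\int_YK\,\Omega^2=2\int_{-1/2}^{1/2}s(a+2s)\,ds=\frac13 .
\end{equation}

Over the open set $S=S^2\setminus(B_1\cup B_2)$ the connection is flat. Its holonomy is trivial, because $\beta$ has integer integral over each $B_i$. Thus $\pi^{-1}(S)$ is the symplectic product $(S,\sigma)\times S^2(1)$, and $K=K_0$ there. Fix a point $z\in S^2\setminus(B_1'\cup B_2')$.

\begin{lemma}\label{ident}
There is a symplectomorphism $Y\to S^2(a)\times S^2(1)$ which, over a small open disc $O$ around $z$, is the product of an area-preserving embedding $O\to S^2(a)$ and the identity of $S^2(1)$.
\end{lemma}
\begin{proof}
The two fixed spheres of $Y$ are sections with self-intersections $\pm2$ and areas $a\pm1$. So $Y$ is the trivial smooth bundle, and its square-zero section class has area $a$. By the classification of ruled surfaces \cite{LM}, there is a symplectomorphism $Y\to S^2(a)\times S^2(1)$ preserving the fiber class.

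Every embedded symplectic sphere in that class is Hamiltonian isotopic to a standard fiber \cite{Gr},\cite{M90}. We may therefore assume that $\pi^{-1}(z)$ is mapped to $\{\infty\}\times S^2(1)$. After composing with a symplectomorphism of the second factor, the map is the identity on this sphere. Its derivative on the trivial symplectic normal bundle is a map $S^2\to Sp(2,\R)\simeq S^1$, which is nullhomotopic. The uniqueness of symplectic tubular neighborhoods now lets us correct the map, by a Hamiltonian isotopy, to have the stated form.
\end{proof}

We take $O$ disjoint from $B_1'\cup B_2'$, and use Lemma \ref{ident} to identify $Y\setminus\pi^{-1}(z)$ with $W$. Then $K$ and $K_0$ both generate circle actions on $W$. They agree on the product region $Z=\pi^{-1}(O\setminus\{z\})$, whose complement in $W$ is compact and invariant under both actions.

Choose a smooth function $\chi$ on $S^2$ which vanishes near $z$ and equals $1$ outside a compact subset of $O$. We write functions on $S^2$ and their pullbacks by $\pi$ with the same letter. Then $\chi\in C_c^\infty(W)$ is invariant under both actions.

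\subsection{Comparing the two actions}
Let $\mu$ be any Calabi quasimorphism on $\tHam(M,\omega)$.

\begin{lemma}\label{both}
We have $\zeta(\chi K)=\zeta(\chi K_0)=0$.
\end{lemma}
\begin{proof}
By Corollary \ref{germ}, it suffices to prove that $\zeta(\chi f(K))$ and $\zeta(\chi f(K_0))$ vanish whenever $f$ vanishes near $0$.

For $i=1,2$ choose a function $\chi_i$ on $S^2$ which equals $1$ near $B_i$ and is supported in the interior of $B_i'$. Put $\chi_0=\chi-\chi_1-\chi_2$, which has compact support in $S\setminus\{z\}$. The differentials of $\chi_0,\chi_1,\chi_2$ are pairwise linearly dependent at every point, and these functions are invariant. So $\chi_0,\chi_1,\chi_2,K$ all Poisson commute, and it suffices to show that each $\zeta(\chi_if(K))$ is zero.

Consider $i=0$. Choose $\psi\in C_c^\infty(S\setminus\{z\})$ equal to $1$ on an open neighborhood $S'$ of $\supp\chi_0$. Let $h\co S^2(1)\to\R$ generate, in time one, a rotation which interchanges the two hemispheres. On the product $\pi^{-1}(S)$, the Hamiltonian $\psi h$ interchanges the sets $S'\times\{K_0>0\}$ and $S'\times\{K_0<0\}$. Each is a product of open surfaces, so both are admissible. The function $\chi_0f(K)$ is a sum of two commuting functions, one supported in each. Thus $\zeta(\chi_0f(K))=0$.

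Consider $i=1,2$. For every $s\in[-\frac12,\frac12]$,
\[ \int_{B_i'}\sigma_s<\frac{a-1}2+s+\frac12=\frac12\int_{S^2}\sigma_s. \]
Hence some compactly supported Hamiltonian $G$ on $(S^2\setminus\{z\},\sigma_s)$ displaces $B_i'$. The flow of $G\circ\pi$ preserves the level $\{K=s\}$, and on it covers the flow of $G$. It therefore displaces the compact set $\pi^{-1}(B_i')\cap\{K=s\}$. This set has arbitrarily small neighborhoods homotopy equivalent to a circle or a point, and so it has an admissible neighborhood. A partition of unity in the variable $s$ now gives $\zeta(\chi_if(K))=0$.

For $K_0$ we repeat the argument of the case $i=0$ on the product $D(a)\times S^2(1)$, with $\chi$ in place of $\chi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The Hamiltonians $\chi K$ and $\chi K_0$ have the same time-one map. Indeed, $\chi=1$ near the invariant set $W\setminus Z$, so both time-one maps are the identity there. On the complement of that set in $M$, the two Hamiltonians coincide.

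If $\mu$ descends to $Ham(M,\omega)$, then Lemmas \ref{basic}(iv) and \ref{both} give $\langle\chi K\rangle=\langle\chi K_0\rangle$. But $K_0$ has mean zero on each sphere of the product, so $\int_M\chi K_0\,\omega^2=0$. For the same reason $\int_Y(1-\chi)K\,\Omega^2=0$, so that $\int_M\chi K\omega^2=1/3$ by (\ref{third}). This is a contradiction.
\end{proof}

\section{Existence}\label{dpsec}

\subsection{The action--Maslov homomorphism}
Let $M$ be simply connected with $[\omega]=c_1$. A Hamiltonian loop $\gamma$ determines a fibration $P\to S^2$ with fiber $M$. In $H^2(P;\R)$ we have three classes:
\begin{itemize}
\item the pullback $\varphi$ of the positive generator of $H^2(S^2;\Z)$;
\item the first Chern class $c$ of the vertical tangent bundle;
\item the coupling class $u$, which restricts to $[\omega]$ on a fiber and satisfies $u^{n+1}=0$.
\end{itemize}
Any class that restricts to zero on a fiber is a multiple of $\varphi$. Hence $u=c+I(\gamma)\varphi$ for a real number $I(\gamma)$, which up to sign is the action--Maslov homomorphism of \cite{Po}. Expanding $u^{n+1}=0$ gives
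\begin{equation}\label{Iformula}
\int_Pc^{n+1}=-(n+1)V\,I(\gamma).
\end{equation}

The next lemma is known (compare \cite{EP09},\cite{M10}), and we recall the argument. We use the notation of \cite{U}: $QH(M,\omega)_0$ is the even undeformed quantum homology, $\rho$ is the spectral invariant, and $\nu$ is the valuation.

\begin{lemma}\label{descend}
If $I\equiv 0$ and $QH(M,\omega)_0$ has a field summand, then $Ham(M,\omega)$ has a stable Calabi quasimorphism.
\end{lemma}
\begin{proof}
Let $e$ be the unit of the field summand. Then $\mu(\tilde\phi)=-V\lim_j\rho(e;\tilde\phi^j)/j$ is a stable Calabi quasimorphism on the universal cover, by \cite{EP03},\cite{EP08} or \cite[Theorem 1.4]{U}.

For a loop $\gamma$, the number $\rho([M];\gamma)$ is the valuation of the Seidel element \cite{Se} of $\gamma$ or of $\gamma^{-1}$, depending on conventions; see \cite[Section 4]{EP03} and \cite{M10}. It is therefore equal to $\pm u(A)$ for a section class $A$ which contributes to that element. The contribution of $A$ lies in $H_{2n+2c(A)}(M)$, so $|c(A)|\leq n$. Since $u=c$, we get $|\rho([M];\gamma)|\leq n$ for every loop.

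The triangle inequality now gives $\rho(e;\gamma^j)\leq\nu(e)+n$ for all $j$, and so $\mu(\gamma)\geq 0$. The same holds for $\gamma^{-1}$. Hence $\mu(\gamma)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toriccor}(i)]
Unequal areas are covered by Proposition \ref{spheres}. For equal areas the quantum homology is semisimple. Also $I\equiv0$, by Branson's theorem \cite{Br} that the action--Maslov homomorphism vanishes on monotone products of projective spaces. So Lemma \ref{descend} applies.
\end{proof}

\subsection{Del Pezzo surfaces}
Let $M_k$ be the blowup of $\CP^2$ at $k\leq 8$ points, with $[\omega]=c_1$. For $k\leq 5$ the following can be deduced from Evans's computation of the symplectomorphism groups \cite{Ev}. Our argument treats all cases together.

\begin{prop}\label{vanish}
For $3\leq k\leq 8$, the homomorphism $I$ vanishes on $\pi_1Ham(M_k)$.
\end{prop}

Fix a loop, with fibration $P$, and a smooth family of compatible almost complex structures on the fibers. Let $E\in H_2(M_k;\Z)$ be an exceptional class. It has area $1$, the least positive period of $\omega$, so its holomorphic representatives cannot degenerate. Thus every fiber contains a unique holomorphic sphere in class $E$, and this sphere is embedded \cite{M90} and regular \cite{HLS}. These spheres form a smooth $S^2$-bundle $\mathcal{E}\subset P$ over $S^2$.

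Let $e\in H^2(P;\R)$ be Poincar\'e dual to $\mathcal{E}$. It restricts on a fiber to the dual of $E$. If $E'$ is another exceptional class and $E\cdot E'=0$, then $\mathcal{E}$ and $\mathcal{E}'$ are disjoint by positivity of intersections, and so $ee'=0$.

Let $\tau\in H^2(\mathcal{E};\R)$ be the first Chern class of the vertical tangent bundle of $\mathcal{E}$. The classes $\tau,\varphi$ form a basis, and
\[ \int_{\mathcal{E}}\varphi^2=0,\qquad\int_{\mathcal{E}}\tau\varphi=2,\qquad\int_{\mathcal{E}}\tau^2=0. \]
The last equality holds because $\tau^2=p_1(\mathcal{E})$ and $\mathcal{E}$ has signature zero. Since $E\cdot E=-1$, there is a number $\alpha(E)$ with $e|_{\mathcal{E}}=-\tau/2+\alpha(E)\varphi$. Splitting the vertical tangent bundle of $P$ along $\mathcal{E}$ gives
\begin{equation}\label{adj}
c|_{\mathcal{E}}=\tau+e|_{\mathcal{E}}=\frac\tau2+\alpha(E)\varphi,\qquad\mbox{and hence}\qquad\int_Pc^2e=2\alpha(E).
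\end{equation}

\begin{lemma}\label{cycle}
Let $m\in\{5,6\}$. Let $E_i$ ($i\in\Z/m$) and $N_1,\ldots,N_r$ be distinct exceptional classes. Suppose that $E_i\cdot E_{i+1}=1$, that all other intersection numbers between distinct classes in this list are zero, and that $\sum_iE_i-\sum_jN_j$ is Poincar\'e dual to $c_1$. Then
\[ \int_Pc^3=-2\sum_j\alpha(N_j). \]
\end{lemma}
\begin{proof}
Write $e_i,n_j$ for the associated classes on $P$, and put $\alpha_i=\alpha(E_i)$. On $\mathcal{E}_i$, each of $e_{i\pm1}$ has degree one on the fibers, and their product vanishes. So there is a number $\beta_i$ such that
\[ e_{i+1}|_{\mathcal{E}_i}=\frac\tau2+\beta_i\varphi,\qquad e_{i-1}|_{\mathcal{E}_i}=\frac\tau2-\beta_i\varphi. \]
The class $\sum_le_l-\sum_jn_j$ therefore restricts on $\mathcal{E}_i$ to $\tau+e_i$, as does $c$. The difference of these two classes is a multiple of $\varphi$, and $\varphi|_{\mathcal{E}_i}\neq0$. Hence $c=\sum_le_l-\sum_jn_j$, and (\ref{adj}) gives
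\[ \int_Pc^3=2\sum_i\alpha_i-2\sum_j\alpha(N_j). \]

It remains to show that $\sum_i\alpha_i=0$. Evaluate each of $\int_Pe_i^2e_{i+1}$ and $\int_Pe_ie_{i+1}^2$ first on $\mathcal{E}_i$ and then on $\mathcal{E}_{i+1}$. This yields
\[ \alpha_i-\beta_i=-2\beta_{i+1},\qquad 2\beta_i=\alpha_{i+1}+\beta_{i+1}. \]
Summing over $i$, the first relation gives $\sum\alpha_i=-\sum\beta_i$ and the second gives $\sum\alpha_i=\sum\beta_i$. So both sums vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Let $H,F_1,\ldots,F_k$ be the standard basis of $H_2(M_k;\Z)$, and let $L_{ij}=H-F_i-F_j$. The classes $F_i$ and $L_{ij}$ are exceptional, and $c_1$ is dual to $3H-\sum F_i$. The classes
\[ F_1,\ L_{12},\ F_2,\ L_{23},\ F_3,\ L_{13} \]
form a cycle as in Lemma \ref{cycle}, with sum $3H-F_1-F_2-F_3$. Hence
\begin{equation}\label{hex}
\int_Pc^3=-2\sum_{j\geq4}\alpha(F_j).
\end{equation}
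For $k=3$ this is zero. For $k\geq4$ the classes
\[ F_1,\ L_{12},\ L_{34},\ F_3,\ L_{13} \]
form a second cycle, with sum $3H-F_1-F_2-F_3-F_4$. Thus also $\int_Pc^3=-2\sum_{j\geq5}\alpha(F_j)$. Comparing with (\ref{hex}) gives $\alpha(F_4)=0$. Relabeling the $F_j$ shows that every $\alpha(F_j)$ is zero. So $\int_Pc^3=0$, and $I=0$ by (\ref{Iformula}).
\end{proof}

\begin{cor}\label{dp}
For $3\leq k\leq8$, the group $Ham(M_k)$ has a stable Calabi quasimorphism.
\end{cor}
\begin{proof}
By \cite[Theorem 1.1]{HKLY}, quantum multiplication by $c_1$, with the Novikov variable set equal to $1$, has a simple eigenvalue. The corresponding eigenspace is a one-dimensional direct summand of the algebra. By monotonicity, $QH(M_k,\omega)_0$ is obtained from this algebra by extending scalars to $\mathbb{C}((T))$, so it too has a field summand. Now apply Proposition \ref{vanish} and Lemma \ref{descend}.
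\end{proof}

\subsection{Small blowups of $\CP^2$}
The existence of two different spectral quasimorphisms on these manifolds was observed in \cite{OT}. The device of combining them so as to cancel on the fundamental group goes back to \cite{M10}.

\begin{prop}\label{smallblow}
If $\lambda<1/3$, then $Ham(X_\lambda)$ has a Hofer-Lipschitz Calabi quasimorphism.
\end{prop}
\begin{proof}
We use the following result of \cite[Part 5]{FOOO}. Each nondegenerate critical point of the potential function of a toric manifold determines a Hofer-Lipschitz Calabi quasimorphism $\mu$ on the universal cover. The fiber $L$ over the valuation of that point is superheavy for $\mu$. In particular, $\zeta_\mu(F)=F(L)$ whenever $F$ is constant on $L$.

The potential of $X_\lambda$ is $z_1+z_2+T^{-\lambda}z_1z_2+T(z_1z_2)^{-1}$. Its critical points are given by
\[ z_1=z_2=z,\qquad T^{-\lambda}z^4+z^3-T=0. \]
For $\lambda<1/3$ the four roots are simple. One has valuation $\lambda$ and three have valuation $1/3$. We obtain quasimorphisms $\mu_1,\mu_2$ whose values on the loop $\gamma$ generated by the moment coordinate $x$ are
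\[ \mu_1(\gamma)=V(\bar t-\lambda),\qquad\mu_2(\gamma)=V(\bar t-\tfrac13), \]
with $\bar t$ as in (\ref{tbar}). These values differ. So $\gamma$ has infinite order, and there is $\theta\in\R$ such that $\mu=\theta\mu_1+(1-\theta)\mu_2$ vanishes on $\gamma$.

This $\mu$ is again a Hofer-Lipschitz Calabi quasimorphism. Since $\pi_1Ham(X_\lambda)\cong\Z$ by \cite{AM}, it vanishes on the whole fundamental group.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

By the classification of symplectic forms on rational surfaces and of monotone four-manifolds (see \cite{LM} and the survey \cite{Sa}), up to scale $(M,\omega)$ is symplectomorphic to one of the following:
\[ \CP^2,\qquad S^2(a)\times S^2(1)\ \ (a\geq1),\qquad X_\lambda\ \ (0<\lambda<1),\qquad M_k\ \ (2\leq k\leq8). \]
A K\"ahler--Einstein form on any of these is monotone. By Tian's theorem \cite{Ti}, a del Pezzo surface has a K\"ahler--Einstein metric unless it is the blowup of $\CP^2$ at one or two points. Together with the uniqueness of the monotone form, this shows that the K\"ahler--Einstein members of the list are exactly $\CP^2$, $S^2(1)\times S^2(1)$, and $M_k$ for $k\geq3$.

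The first two of these have stable Calabi quasimorphisms on $Ham$ by \cite{EP03}, their Hamiltonian groups having finite fundamental group. The others have them by Corollary \ref{dp}.

Now consider the remaining members. The manifolds $S^2(a)\times S^2(1)$ with $a>1$ have no Calabi quasimorphism on $Ham$, by Proposition \ref{spheres}. The same holds for the toric manifold $M_2$ by Corollary \ref{toriccor}(ii), and for $X_\lambda$ with $\lambda\geq1/3$ by Proposition \ref{hirz}. Finally, for $\lambda<1/3$ the group $Ham(X_\lambda)$ has no stable Calabi quasimorphism by Proposition \ref{hirz}, but it has a Hofer-Lipschitz one by Proposition \ref{smallblow}. This proves both parts of the theorem. \qed

\end{document}
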